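\documentclass[a4paper, 12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Thmint}{Theorem}
\renewcommand{\theThmint}{\Alph{Thmint}}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem*{Remint}{Remark}

\newcommand{\Cs}{C$^\ast$}
\newcommand{\IC}{\mathbb C}
\newcommand{\IM}{\mathbb M}
\newcommand{\IN}{\mathbb N}
\newcommand{\IZ}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fF}{\mathfrak F}
\newcommand{\acts}{\curvearrowright}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Prob}{Prob}

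\title[Embedding into amenable actions on stably finite simple \Cs-algebras]
{Trace-preserving actions of exact groups embed into amenable actions on unital stably finite simple \Cs-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an equivariant embedding theorem for stably finite simple \Cs-algebras.
Let a countable exact group act on a separable unital nuclear \Cs-algebra, preserving a faithful tracial state.
Then the action embeds into an amenable action on a unital simple nuclear $\cZ$-stable stably finite \Cs-algebra, and the embedding is a weak equivalence in equivariant KK-theory.
The proof combines Toeplitz--Pimsner algebras with a construction of equivariant bimodules of finite tracial dimension.
\end{abstract}
\maketitle

\section{Introduction}
Amenable actions of non-amenable groups on simple \Cs-algebras were discovered in \cite{Suzeq}.
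Recall that an action of a countable group $\Gamma$ on a \Cs-algebra $A$ is \emph{amenable} \cite{AD} if there is an equivariant conditional expectation of $\ell^\infty(\Gamma)\mathbin{\bar\otimes}A^{\ast\ast}$ onto $A^{\ast\ast}$.
See \cite{BEW} and \cite{OS} for the general theory.
For \emph{purely infinite} algebras there are now both an embedding theory and a classification.
Actions of exact groups on separable exact \Cs-algebras embed into amenable actions on $\mathcal O_2$ \cite{Suz21}.
Amenable actions on separable nuclear \Cs-algebras embed into amenable actions on Kirchberg algebras without change of the equivariant Kasparov class (\cite{OS}, Theorem 6.1, building on \cite{Pim}, \cite{Kum}, \cite{Mey}).
This class then classifies the outer ones \cite{GS}.

For \emph{stably finite} simple algebras, even examples have been hard to find.
Suzuki gave the first ones, which are non-unital, in \cite{Suzsf}.
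He gave a more systematic non-unital construction in \cite{SuzP}, where he singles out the control of the Kasparov class as a main difficulty.
The unital existence problem (\cite{GGKNV}, Problem D) was recently solved for free groups by a Baire category argument \cite{SuzAF}.
Meanwhile, Gardella \cite{Gar} has classified amenable strongly outer actions of groups with the Haagerup property on unital stably finite classifiable \Cs-algebras.
The purpose of this article is to supply the corresponding embedding theorem, for all exact groups.

A morphism in KK$^\Gamma$ is a \emph{weak equivalence} \cite{MN} if it is invertible in KK$^H$ for every finite subgroup $H$.
If $\Gamma$ satisfies the strong Baum--Connes conjecture, for instance if it has the Haagerup property \cite{HK}, then weak equivalences are KK$^\Gamma$-equivalences.

\begin{Thmint}\label{Thmint:Main}
Let $\Gamma$ be a countable exact group.
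Let $\alpha\colon\Gamma\acts D$ be an action on a separable unital nuclear \Cs-algebra with a faithful $\Gamma$-invariant tracial state.
Then there are
\begin{itemize}
\item a unital simple separable nuclear $\cZ$-stable stably finite \Cs-algebra $B$,
\item an amenable strongly outer action $\Gamma\acts B$, and
\item a $\Gamma$-equivariant unital embedding $D\rightarrow B$ which is a weak equivalence.
\end{itemize}
\end{Thmint}

The theorem applies, for instance, to every action on a compact metrizable space with an invariant probability measure of full support.
It does not assume the universal coefficient theorem.
Already the case $D=\IC$ shows that every countable exact group acts amenably on a unital stably finite classifiable \Cs-algebra, which can be taken projectionless with the K-theory of $\cZ$.
Under the strong Baum--Connes conjecture this action is KK$^\Gamma$-equivalent to $\IC$.
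This is the stably finite form, for countable groups, of the theorem on $\mathcal O_\infty$ in \cite{Suzsf}.
More generally, every nuclear Kasparov class occurs once a summand is added for the unit.

\begin{Thmint}\label{Thmint:Range}
Let $\Gamma$ be a countable exact group, and let $J$ be any separable nuclear $\Gamma$-\Cs-algebra.
Then there is an amenable strongly outer action of $\Gamma$ on a unital simple separable nuclear $\cZ$-stable stably finite \Cs-algebra $B$ which is weakly equivalent to $\IC\oplus J$, with $[1_B]$ corresponding to $(1,0)$.
\end{Thmint}

Besides the unital case, \cite{SuzAF} lists one more class in which the existence problem had been open, namely the stably projectionless simple algebras with a tracial state.
That article settles it for free groups.
Our construction settles it for all countable groups.

\begin{Thmint}\label{Thmint:State}
Every countable group admits an amenable action on a simple separable nuclear $\cZ$-stable stably projectionless \Cs-algebra with a tracial state.
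\end{Thmint}

The algebra $B$ is, up to a tensor factor, a Toeplitz--Pimsner algebra, as in \cite{OS} and \cite{SuzP}.
The correspondence used in \cite{OS} has infinite dimension, which forces pure infiniteness.
We use instead a correspondence of dimension at most $1/2$ with respect to every tracial state.
The main work is to find equivariant bimodules of finite dimension which move the ideals of $D$ (Proposition \ref{Prop:bimodule}).
We first find such a bimodule over a tracial completion, by a Rokhlin type argument.
We then make its inner products take values in the \Cs-algebra, by an excision argument modelled on property (SI) of Matui--Sato \cite{MS} and its equivariant version \cite{Sza}.
The pasting by convex interpolation in Lemma \ref{Lem:P} is adapted from \cite{SuzAF}, which builds on \cite{FSZ}.

\begin{Remint}
(1): Exactness is necessary in Theorems \ref{Thmint:Main} and \ref{Thmint:Range}, by Corollary 3.6 of \cite{OS}.

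\vspace{5pt}
\noindent
(2): When $\Gamma$ is amenable, the faithful invariant trace in Theorem \ref{Thmint:Main} is also necessary, since $B$ then has one.
For general $\Gamma$, the obvious necessary condition is weaker: $D$ must have a non-empty compact convex invariant set of faithful tracial states.
We do not know if this condition suffices.

\vspace{5pt}
\noindent
(3): When $\Gamma$ is amenable and $D\rtimes\Gamma$ satisfies the universal coefficient theorem, Schafhauser's theorem \cite{Sch} embeds $\alpha$ into an inner action on a simple AF-algebra.
That argument does not preserve K-theory, and it has no analogue for non-amenable groups.
\end{Remint}

\subsection*{Notations}
We denote by $\cZ$ the Jiang--Su algebra, with the trivial action.
The unique tracial state of a monotracial algebra is denoted by $\tr$.
We fix a unital copy of $C([0,1])$ in $\cZ$ on which $\tr$ is the Lebesgue measure (\cite{Ror}, Theorem 2.1).

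Let $\tau$ be a bounded trace on $A$.
For a positive matrix $x$ over $A$, put $d_\tau(x):=\lim_n(\Tr\otimes\tau)(x^{1/n})$.
For a Hilbert $A$-module $E$, put
\[\dim_\tau E:=\sup d_\tau\bigl([\ip{\xi_i,\xi_j}]_{i,j}\bigr),\]
where $(\xi_i)$ runs over the finite families in $E$, or equivalently in a generating subset.
This is the Murray--von Neumann dimension of $E\otimes_AL^2(A,\tau)$.
The adjointable operators on $E$ carry an induced trace $\Tr_\tau$, with $\Tr_\tau(1)=\dim_\tau E$ (see \cite{LN}, Section 1).

A \emph{$\Gamma$-correspondence} from $D$ to $A$ is a Hilbert $A$-module with a non-degenerate left action of $D$ and a compatible action of $\Gamma$.

\section{Proofs}
We begin with the construction of simple algebras.
In the first lemma, $\Gamma$ is any countable group.

\begin{Lem}\label{Lem:Toeplitz}
Let $A_0$ be a separable nuclear $\Gamma$-\Cs-algebra, and put $A:=A_0\otimes\cZ$.
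Let $E_1,E_2,\ldots$ be countably generated $\Gamma$-correspondences over $A$ with the following properties.
\begin{enumerate}
\item For each $n$ there is $C_n$ such that $\dim_\tau E_n\leq C_n\|\tau\|$ for all bounded traces $\tau$ on $A$.
\item The only ideals $I$ of $A$ with $\ip{E_n,IE_n}\subset I$ for all $n$ are $\{0\}$ and $A$.
\end{enumerate}
Then there are a simple separable nuclear $\Gamma$-\Cs-algebra $\cT$ and a non-degenerate equivariant inclusion $A\subset\cT$ which is a KK$^\Gamma$-equivalence.
If $A$ has a tracial state, then so does $\cT$.
If $\Gamma\acts A$ is amenable, then so is $\Gamma\acts\cT$.
\end{Lem}
\begin{proof}
Identify $A\otimes\cZ$ with $A$ by means of an isomorphism $\cZ\otimes\cZ\cong\cZ$.
For a correspondence $E'$ over $A$ and a positive $z\in\cZ$ of norm one, regard $E'\otimes\overline{z\cZ}$ as a correspondence over $A$, with the left action on $E'$.
Its $\tau$-dimension is $d_{\tr}(z)\dim_\tau E'$.
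For any ideal $I$, replacing $E'$ by $E'\otimes\overline{z\cZ}$ does not change the ideal generated by $\ip{E',IE'}$.
Choose $z_n$ and $z_n'$ with supports so small that
\[E:=\bigoplus_n\bigl(E_n\otimes\overline{z_n\cZ}\bigr)\oplus\bigoplus_n\bigl(A\otimes\overline{z_n'\cZ}\bigr)\]
satisfies $\dim_\tau E\leq\|\tau\|/2$ for all $\tau$.

Let $\cT$ be the Toeplitz--Pimsner algebra of $E$, acting on the Fock module $\mathcal F:=\bigoplus_{k\geq0}E^{\otimes k}$.
It is nuclear (\cite{BO}, Section 4.6), and $A\subset\cT$ is a KK$^\Gamma$-equivalence (\cite{Pim}, Theorem 4.4 and Remark 4.10).
The fixed point algebra of the gauge action is an inductive limit of iterated extensions of the algebras of compact operators on the $E^{\otimes k}$.
These are equivariantly Morita equivalent to $A$.
So if $\Gamma\acts A$ is amenable, then so is the action on the fixed point algebra, and hence the action on $\cT$ (\cite{OS}, Theorem 5.1 and the proof of Theorem 6.1).

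The restriction $\tau_E$ of $\Tr_\tau$ to the left action of $A$ on $E$ is a trace of norm at most $\|\tau\|/2$.
Moreover $\dim_\tau(E'\otimes_AE)=\dim_{\tau_E}E'$ for all $E'$ (\cite{LN}, Section 1).
Hence $\dim_\tau\mathcal F\leq2\|\tau\|$.
Thus $\Tr_\tau$ is a bounded trace on $\cT$, and it dominates $\tau$ on $A$.

It remains to prove simplicity.
Let $I$ be an ideal of $\cT$ containing a positive element $x$ of norm one.
Fix a sufficiently large finite sum $E'$ of the above summands of $E$.
Let $\cT'$ be the $\ast$-algebra generated by $A$ and the creation operators $T_\xi$, $\xi\in E'$.
We can find $x_0\in\cT'$ and a finite sum $\zeta\in\mathcal F$ of elementary tensors over $E'$ such that
\[\|x-x_0\|<\tfrac14,\qquad\|\zeta\|\leq1,\qquad\|\ip{\zeta,x_0\zeta}\|>\tfrac12.\]
Let $T_\zeta\in\cT'$ be the corresponding sum of creation operators.
Let $\eta$ belong to a summand $A\otimes\overline{z_n'\cZ}$ orthogonal to $E'$, with $\|\eta\|\leq1$, and put $V:=T_\zeta T_\eta$.
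Since $T_\eta^\ast T_\xi=0$ for $\xi\in E'$, we have
\[V^\ast yV=\ip{\eta,\ip{\zeta,y\zeta}\eta}\in A\qquad\text{for }y\in\cT'+\IC1.\]
In particular $\|V\|\leq1$.
Take $\eta=u\otimes z_n'$, with $u$ far out in an approximate unit of $A$.
Then $\|V^\ast x_0V\|>1/2$, while $V^\ast x_0V$ is within $1/4$ of $I$.
So $A\rightarrow\cT/I$ is not isometric, that is, $I\cap A\neq\{0\}$.
This ideal of $A$ contains $\ip{E,(I\cap A)E}$, so it equals $A$ by (2).
Hence $I=\cT$.
\end{proof}

Put $\Omega:=[0,1]^\Gamma$, with the product Lebesgue measure and the shift $(g\omega)_h:=\omega_{g^{-1}h}$.
For a finite symmetric set $L\subset\Gamma$, define $r_h\in C(\Omega)$, $h\in\Gamma$, by
\[r_h(\omega):=\Bigl(\omega_h-\max_{t\in L\setminus\{e\}}\omega_{ht}\Bigr)_+,\]
where an empty maximum is $0$.
We call them the \emph{$L$-markers}.
They satisfy
\[r_{gh}(g\omega)=r_h(\omega),\qquad r_hr_{h'}=0\ \text{ if }h^{-1}h'\in L\setminus\{e\},\qquad r_h(\delta_e)=\delta_{h,e}.\]

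From now until the end of the proof of Theorem \ref{Thmint:Range}, $\Gamma$ is exact.
Fix finite symmetric sets $e\in\Sigma_1\subset\Sigma_2\subset\cdots$ with union $\Gamma$.

\begin{Lem}\label{Lem:P}
There is a non-empty metrizable compact convex set $P$ with an affine action of $\Gamma$ such that the following hold.
\begin{enumerate}
\item There are finite sets $K_n\subset\Gamma$ and continuous maps $\mu_n\colon P\rightarrow\Prob(K_n)$ with $\sup_p\|\mu_n(gp)-g\mu_n(p)\|_1\rightarrow0$ for all $g\in\Gamma$.
\item For every non-empty open set $U\subset P$, there is a continuous equivariant map $\pi_U\colon P\times\Omega\rightarrow P$ with $\pi_U(p,\delta_e)\in U$ for all $p\in P$.
\end{enumerate}
\end{Lem}
\begin{proof}
Given a finite set $K_n$, let $Y_n(\delta)$ be the set of maps $m\colon\Gamma\rightarrow\Prob(\Gamma)$ such that
\[\supp m(g)\subset gK_n,\qquad\|m(g)-m(gs)\|_1\leq\delta\qquad(g\in\Gamma,\ s\in\Sigma_n).\]
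This set is convex, and it is compact under pointwise convergence.
The group acts on it by $(hm)(g):=h\,m(h^{-1}g)$.
By exactness we can choose $K_n$ so that $Y_n(1/n)\neq\emptyset$ (\cite{BO}, Theorem 5.1.6).
Put
\[\delta_{n,k}:=\frac{1+1/k}{n},\qquad P:=\prod_{n,k\geq1}Y_n(\delta_{n,k}).\]
Then $\mu_n(p):=p_{n,1}(e)$ satisfies (1).

Let $U$ be given.
Move a point of $U$ slightly towards a point of $\prod_{n,k}Y_n(1/n)$.
This yields $q\in U$, $N\in\IN$, a finite set $W\subset\Gamma$, and $\eta>0$ with two properties.
First, $p\in U$ whenever $p_{n,k}(g)=q_{n,k}(g)$ for all $n,k\leq N$ and $g\in W$.
Second, for $n,k\leq N$, we have $q_{n,k}\in Y_n(\delta_{n,k}-\eta)$ and $\delta_{n,N+1}\leq\delta_{n,k}-\eta$.

Choose a finitely supported $\chi\colon\Gamma\rightarrow[0,1]$ which is $1$ on $W$ and satisfies $|\chi(g)-\chi(gs)|\leq\eta/2$ for $s\in\Sigma_N$.
A function decreasing linearly in the $\Sigma_N$-word distance from $W$ will do.
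Put $V:=(\supp\chi)\Sigma_N$, and let $r_h$ be the $VV^{-1}$-markers.
For $n,k\leq N$, define
\[\pi_U(p,\omega)_{n,k}(g):=p_{n,N+1}(g)+\sum_{h\in\Gamma}r_h(\omega)\chi(h^{-1}g)\bigl((hq_{n,k})(g)-p_{n,N+1}(g)\bigr).\]
Leave the other coordinates of $p$ unchanged.

For fixed $\omega$, $g$, and $s\in\Sigma_N$, at most one $h$ contributes to the values at $g$ and $gs$.
So these two values are taken from two convex combinations of $p_{n,N+1}$ and $hq_{n,k}$, whose coefficients differ by at most $\eta/2$.
Both $p_{n,N+1}$ and $hq_{n,k}$ lie in $Y_n(\delta_{n,k}-\eta)$.
Hence $\pi_U(p,\omega)\in P$.
The map is continuous and equivariant, and $\pi_U(p,\delta_e)_{n,k}$ agrees with $q_{n,k}$ on $W$.
\end{proof}

Let $S$ be the tensor power of $\cZ$ indexed by the $\Gamma$-set $(\Gamma\sqcup\{\ast\})\times\IN$, where $\ast$ is a fixed point.
As a \Cs-algebra, $S\cong\cZ$.
There are equivariant isomorphisms $S\cong S\otimes S\cong S\otimes\cZ$, and $S$ contains $C(\Omega)\otimes\cZ$ equivariantly.
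Put
\[\fB:=C(P)\otimes S=C(P,S),\]
and denote the diagonal action by $\beta$.
The following proposition is the heart of the article.

\begin{Prop}\label{Prop:bimodule}
Let $(D,\alpha)$ be as in Theorem \ref{Thmint:Main}, and let $a_0\in D$ be positive and nonzero.
Then there is a countably generated $\Gamma$-correspondence $\cH$ from $D$ to $\fB$ such that
\begin{enumerate}
\item $\cH$ has dimension at most $2$ with respect to every tracial state of $\fB$,
\item $\ip{\xi,a_0\xi}$ is full in $\fB$ for some $\xi\in\cH$.
\end{enumerate}
\end{Prop}

We need some preparation.
Let $\tau$ be the faithful invariant tracial state of $D$.
Let $\cR$ be the II$_1$ factor generated by $S$ in its tracial representation.
Let $\cM$ be the $\Gamma$-\Cs-algebra of norm-bounded $\|\cdot\|_2$-continuous maps $P\rightarrow\cR$, and write $\|x\|_2:=\sup_p\|x(p)\|_2$.
The unit ball of $\cM$ is $\|\cdot\|_2$-complete.
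By Kaplansky's density theorem and a partition of unity, the unit ball of $\fB$ is $\|\cdot\|_2$-dense in it.
The same holds for columns over these algebras.

For a positive matrix $x$ over $\cM$, put $d_p(x):=d_{\tr}(x(p))$ and $\rk x:=\sup_pd_p(x)$.
The algebra $\fB$ is nuclear and $\cZ$-stable, and its tracial states are the averages of the traces $x\mapsto\tr(x(p))$.
So by \cite{Ror} (Theorem 4.5 and Proposition 3.2) and \cite{Haa}, positive matrices $x,y$ over $\fB$ satisfy
\begin{equation}\label{eq:comp}
\rk x<\inf_pd_p(y)\quad\Longrightarrow\quad x\text{ is Cuntz subequivalent to }y.
\end{equation}

Let $N$ be $\fB$ or $\cM$.
An \emph{$N$-valued coefficient} is a map $c\colon\Gamma\times D\rightarrow N$ of the form $c(g,a)=\ip{\xi,a(g\xi)}$, where $\xi$ is a vector in a $\Gamma$-correspondence from $D$ to $N$.
Put $\|c\|:=\|c(e,1)\|$, so that $\|c(g,a)\|\leq\|c\|\|a\|$.
The Gram matrix of vectors $a_i(g_i\xi)$ is
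\begin{equation}\label{eq:Gram}
\bigl[\beta_{g_i}\bigl(c(g_i^{-1}g_j,\alpha_{g_i}^{-1}(a_i^\ast a_j))\bigr)\bigr]_{i,j}.
\end{equation}
By the GNS construction, a map which is linear in $a$ is a coefficient exactly when all the matrices \eqref{eq:Gram} are positive.
Hence sums and pointwise norm limits of coefficients are coefficients.
For $x\in N$, the coefficient of $\xi x$ is
\[c^x(g,a):=x^\ast c(g,a)\beta_g(x).\]
Let $\dim c$ be the supremum of $\rk$ over the matrices \eqref{eq:Gram}.
Then $\dim(c+c')\leq\dim c+\dim c'$ and $\dim c^x\leq\dim c$.

We first solve the problem over $\cM$.

\begin{Lem}\label{Lem:model}
There are a unital $\ast$-homomorphism $\theta\colon D\rightarrow\cM$ and unitaries $u_g\in\cM$ such that, for all $a\in D$, $p\in P$, and $g,h\in\Gamma$,
\[\tr(\theta(a)(p))=\tau(a),\qquad u_{gh}=u_g\beta_g(u_h),\qquad\theta(\alpha_g(a))=u_g\beta_g(\theta(a))u_g^\ast.\]
\end{Lem}
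\begin{proof}
The factor $\cR$ contains $L^\infty(\Omega)\mathbin{\bar\otimes}\cR_0$ equivariantly, where $\cR_0$ is a hyperfinite II$_1$ factor with the trivial action.
So it suffices to construct $\cR_0$-valued functions of $(p,\omega)\in P\times\Omega$.
Since $D$ is nuclear, Connes' theorem \cite{Con} gives a trace-preserving embedding $\iota\colon D\rightarrow\cR_0$.
It also shows that any two such embeddings are approximately unitarily equivalent in $\|\cdot\|_2$.

We use a standard coupling (see \cite{AS}).
For a finitely supported $m\in\Prob(\Gamma)$, let $\gamma(m,\omega)$ be the almost surely unique $h\in\supp m$ minimizing $-\log(\omega_h)/m_h$.
Then $\gamma(gm,g\omega)=g\gamma(m,\omega)$.
If $m_hm'_h>0$, the event $\gamma(m,\omega)=\gamma(m',\omega)=h$ has probability
\[\Bigl(\sum_t\max\{m_t/m_h,\,m'_t/m'_h\}\Bigr)^{-1}\geq\frac{\min\{m_h,m'_h\}}{\sum_t\max\{m_t,m'_t\}}.\]
Summing over $h$, we see that
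\begin{equation}\label{eq:couple}
\gamma(m,\omega)\neq\gamma(m',\omega)\ \text{ with probability at most }\|m-m'\|_1.
\end{equation}

Pass to a subsequence in Lemma \ref{Lem:P} (1) so that the error is at most $4^{-n}$ for $g\in\Sigma_n$.
Put $\gamma_n(p,\omega):=\gamma(\mu_n(p),\omega)\in K_n$.
For $g\in\Sigma_n$ and every $p$, we have $g\gamma_n(g^{-1}p,g^{-1}\omega)=\gamma_n(p,\omega)$ outside a set of measure at most $4^{-n}$.
Choose increasing finite sets $D_n\subset D$ with dense union.
For $n\in\IN$ and $t\in\Gamma$, choose a unitary $v_{n,t}\in\cR_0$ with
\[\|v_{n,t}\iota(x)v_{n,t}^\ast-\iota(\alpha_t(x))\|_2\leq2^{-n}\qquad\text{for }x\in\textstyle\bigcup_{h\in K_n}\alpha_h^{-1}(D_n).\]
Define
\[\theta_n(a)(p,\omega):=\iota\bigl(\alpha_{\gamma_n(p,\omega)}^{-1}(a)\bigr),\qquad V_n(p,\omega):=v_{n,\,\gamma_{n+1}(p,\omega)^{-1}\gamma_n(p,\omega)}.\]
These belong to $\cM$ by \eqref{eq:couple}.
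Each $\theta_n$ is a unital $\ast$-homomorphism which induces $\tau$ at every $p$.
For $g\in\Sigma_n$ and $a\in D_n$, we have
\begin{gather*}
\|\beta_g(\theta_n(a))-\theta_n(\alpha_g(a))\|_2\leq2^{1-n}\|a\|,\qquad\|\beta_g(V_n)-V_n\|_2\leq2^{2-n},\\
\|V_n\theta_n(a)V_n^\ast-\theta_{n+1}(a)\|_2\leq2^{-n}.
\end{gather*}
Put $W_n:=V_{n-1}\cdots V_1$.
By the last two estimates, the $\|\cdot\|_2$-limits
\[\theta(a):=\lim_nW_n^\ast\theta_n(a)W_n,\qquad u_g:=\lim_nW_n^\ast\beta_g(W_n)\]
exist.
They have the required properties, the last one by the first estimate.
\end{proof}

Thus $\cM$ is a $\Gamma$-correspondence from $D$ to $\cM$, with the left action $\theta$ and the $\Gamma$-action $x\mapsto u_g\beta_g(x)$.
The vector $1$ has the coefficient $c^0(g,a):=\theta(a)u_g$, and $\dim c^0\leq1$.
The next lemma puts all coefficients in a common approximate form.

\begin{Lem}\label{Lem:form}
Let $\fF\subset\Gamma\times D$ be finite and let $\epsilon>0$.
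There are a finite set $K\subset\Gamma$, positive functions $\nu_h\in C(P)$, $h\in K$, with $\sum_h\nu_h^2=1$, integers $k,l$, and a unital completely positive map $\varphi\colon D\rightarrow\IM_k$ with the following properties.
For $N=\fB$ or $\cM$, and for columns $W_h\in N^{kl}$, $h\in K$, put
\[c_W(g,a):=\sum_{h\in K\cap gK}\nu_h\,\beta_g(\nu_{g^{-1}h})\,\beta_h\bigl(W_h^\ast(\varphi(\alpha_h^{-1}(a))\otimes1_l)W_{g^{-1}h}\bigr).\]
\begin{enumerate}
\item The map $c_W$ is an $N$-valued coefficient, and $\|c_W\|\leq\max_h\|W_h\|^2$.
\item For every $N$-valued coefficient $c$, there are columns with $W_h^\ast W_h=\beta_h^{-1}(c(e,1))$ such that $\|c(g,a)-c_W(g,a)\|\leq\epsilon\|c\|$ on $\fF$.
\end{enumerate}
Consequently, every $\cM$-valued coefficient $c$ is the pointwise $\|\cdot\|_2$-limit of a sequence of $\fB$-valued coefficients $b_i$ with $\|b_i\|\leq\|c\|$.
\end{Lem}
\begin{proof}
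Put $K:=K_n$ and $\nu_h(p):=\mu_n(p)(h)^{1/2}$.
The function $\sum_{h\in K\cap gK}\nu_h\beta_g(\nu_{g^{-1}h})$ is at most $1$.
For large $n$, it is uniformly as close to $1$ as we wish for all $g$ occurring in $\fF$.
By nuclearity, choose unital completely positive maps $\varphi\colon D\rightarrow\IM_k$ and $\psi\colon\IM_k\rightarrow D$ such that $\psi\circ\varphi$ is close to the identity on the elements $\alpha_h^{-1}(a)$, for $h\in K$ and $(g,a)\in\fF$.
Put $l:=k|K|$.

(1): Write $\varphi=V^\ast\pi(\cdot)V$ for a representation $\pi$ on a Hilbert space $H$.
On $\ell^2(\Gamma)\otimes H\otimes N^l$, let $a$ act by $\pi(\alpha_h^{-1}(a))$ on the $h$-th summand, and let $\Gamma$ act by the left translation and $\beta$.
Then $c_W$ is the coefficient of $\sum_h\delta_h\otimes(V\otimes1)\beta_h(W_h)\nu_h$.

(2): Let $c$ be the coefficient of $\xi$.
The map $\Phi(a):=[\ip{h^{-1}\xi,a(h'^{-1}\xi)}]_{h,h'\in K}$ is completely positive, and
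\[\beta_h\bigl(\Phi(\alpha_h^{-1}(a))_{h,g^{-1}h}\bigr)=c(g,a)\qquad\text{for }h\in K\cap gK.\]
The square root of the Choi matrix of $\Phi\circ\psi$ gives columns $W_h\in N^{kl}$ with $\Phi(\psi(x))_{h,h'}=W_h^\ast(x\otimes1_l)W_{h'}$.
They satisfy (2).

For the last assertion, approximate each $W_h$ in $\|\cdot\|_2$ by columns over $\fB$ of no larger norm.
Then let $\fF$ increase to a dense set and let $\epsilon\rightarrow0$.
\end{proof}

Let $d>0$.
We call a bounded sequence $(b_i)$ of $\fB$-valued coefficients \emph{$d$-thin} if there is a bounded sequence $(c_i)$ of $\cM$-valued coefficients such that $\dim c_i\leq d$ and
\[\|b_i(g,a)-c_i(g,a)\|_2\rightarrow0\qquad\text{for all }(g,a)\in\Gamma\times D.\]
The sum of a $d$-thin sequence and a $d'$-thin sequence is $(d+d')$-thin.
If $(b_i)$ is $d$-thin and $x_i\in\fB$ are contractions, then $(b_i^{x_i})$ is $d$-thin.

The next lemma says that coefficients of small support can be approximated \emph{in norm} by thin sequences.
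This is where the faithfulness of $\tau$ enters.

\begin{Lem}\label{Lem:small}
Let $\fF\subset\Gamma\times D$ be finite, and let $\epsilon,d,C>0$.
There is $\delta>0$ with the following property.
Suppose that $(b_i)$ is a sequence of $\fB$-valued coefficients with $\|b_i\|\leq C$ and $\rk b_i(e,1)\leq\delta$.
Then there is a $d$-thin sequence $(b_i')$ with $\|b_i'(g,a)-b_i(g,a)\|\leq\epsilon$ for all $i$ and all $(g,a)\in\fF$.
\end{Lem}
\begin{proof}
We may assume $C=1$.
Apply Lemma \ref{Lem:form} to $\fF$ and $\epsilon/2$, and keep its notation.
Put $G:=\{\alpha_h^{-1}(a):h\in K,\ (g,a)\in\fF\}$.

We first make the choices which do not depend on $(b_i)$.
The map $\varphi$ corresponds to a positive functional on $\IM_k(D)$, which is a weak-$\ast$ limit of positive combinations of pure states.
Hence there are pure states $\phi_1,\ldots,\phi_m$ of $D$ and elements $x_{nj}\in D$ ($n\leq m$, $j\leq k$) such that the numbers
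\[\varphi_n(a)_{jj'}:=\phi_n(x_{nj}^\ast ax_{nj'})\]
satisfy $\sum_n\varphi_n(a)\approx\varphi(a)$ on $G$.
By excision \cite{AAP}, there are positive $y_n\in D$ of norm one such that $v_{nj}:=x_{nj}y_n$ satisfy
\begin{equation}\label{eq:exc}
v_{nj}^\ast av_{nj'}\approx\varphi_n(a)_{jj'}\,y_n^2\qquad\text{for }a\in G.
\end{equation}
The first tolerance is chosen small in terms of $\epsilon,k,l$, and the second in terms of $\epsilon,k,l,m,|K|$.

Write $S=S_1\otimes S_2$ with $S_1\cong S_2\cong S$.
Let $L$ be a finite symmetric set containing $K^{-1}gK$ for all $g$ occurring in $\fF$, and let $r_e$ be the $L$-marker at $e$.
Choose mutually orthogonal positive elements $z_{ns}\in\cZ$ of norm one ($n\leq m$, $s\leq l$) whose sum has a support projection $z$ of trace at most $d$.
Put
\[w_{ns}:=r_e\otimes z_{ns}\in C(\Omega)\otimes\cZ\subset S_2.\]
These elements are mutually orthogonal, and each is orthogonal to the translates of all of them by $L\setminus\{e\}$.
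Since $\tau$ and $\tr$ are faithful,
\[\kappa:=\min_{n,s}\,(\tau\otimes\tr)\bigl((y_n^2\otimes w_{ns}^2-\tfrac12)_+\bigr)>0.\]
Choose $\delta>0$ with $k|K|\delta<\kappa/2$.

Apply Lemmas \ref{Lem:model} and \ref{Lem:form} with $S_1$ in place of $S$.
We obtain $c^0$, and $C(P,S_1)$-valued coefficients $b^0_i$ with $\|b_i^0\|\leq1$ which converge to $c^0$ pointwise in $\|\cdot\|_2$.
Let $b^0_i$ be the coefficient of $\xi_i\in\cH_i$, and put
\[q_{ns}:=b^0_i(e,y_n^2)\otimes w_{ns}^2\in\fB.\]
We suppress the index $i$ in $q_{ns}$ and in the objects $W,Y,X,\zeta$ below.
After discarding finitely many of the $b_i^0$, we have $d_p((q_{ns}-\frac12)_+)\geq\kappa/2$ for all $i$ and $p$.

Now let $(b_i)$ be given, and let $W_h=(W_{(j,s),h})_{j,s}$ be the columns for $b_i$ from Lemma \ref{Lem:form} (2).
Each entry $x$ of $W_h$ is a contraction with $\rk x^\ast x\leq\delta$.
So the row $Y_s:=(W_{(j,s),h})_{(j,h)}$ satisfies $\|Y_s\|^2\leq k|K|$ and $\rk Y_s^\ast Y_s<\kappa/2$.
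By \eqref{eq:comp}, there is a row $R$ over $\fB$ with $R^\ast(q_{ns}-\frac12)_+R$ as close to $Y_s^\ast Y_s$ as we wish.
Put $X^{ns}:=f(q_{ns})R$, where $f(t)^2=(t-\frac12)_+/t$.
Since $f(t)^2\leq2(t-\frac12)_+$, we obtain
\begin{equation}\label{eq:X}
(X^{ns})^\ast q_{ns}X^{ns}\approx Y_s^\ast Y_s,\qquad\|X^{ns}\|^2\leq2k|K|+1.
\end{equation}

In the $\Gamma$-correspondence $\cH_i\otimes S_2$ from $D$ to $\fB$, define
\begin{equation}\label{eq:zeta}
\zeta_h:=\sum_{n,s,j}(v_{nj}\xi_i\otimes w_{ns})X^{ns}_{(j,h)}\quad(h\in K),\qquad\zeta:=\sum_{h\in K}(h\zeta_h)\nu_h.
\end{equation}
For $a\in G$, the orthogonality of the $w_{ns}$, \eqref{eq:exc}, and \eqref{eq:X} give
\begin{align*}
\ip{\zeta_h,a\zeta_{h'}}
&\approx\sum_{n,s,j,j'}\varphi_n(a)_{jj'}\,(X^{ns}_{(j,h)})^\ast q_{ns}X^{ns}_{(j',h')}\\
&\approx\sum_{s,j,j'}\varphi(a)_{jj'}\,W_{(j,s),h}^\ast W_{(j',s),h'}
=W_h^\ast(\varphi(a)\otimes1_l)W_{h'}.
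\end{align*}
By the choice of the tolerances, the total error is at most $\epsilon/2$.
Let $b_i'$ be the coefficient of $\zeta$.
For $(g,a)\in\fF$, the choice of $L$ gives $\ip{h\zeta_h,a(gh'\zeta_{h'})}=0$ unless $h=gh'$.
Hence
\[b_i'(g,a)=\sum_{h\in K\cap gK}\nu_h\,\beta_g(\nu_{g^{-1}h})\,\beta_h\bigl(\ip{\zeta_h,\alpha_h^{-1}(a)\zeta_{g^{-1}h}}\bigr).\]
This is within $\epsilon/2$ of $c_W(g,a)$, and so within $\epsilon$ of $b_i(g,a)$.

It remains to see that $(b_i')$ is $d$-thin.
Regard $\cM$ as a $\Gamma$-correspondence by means of the above $\theta$ and $u$, which commute with $S_2$.
In \eqref{eq:zeta}, replace $v_{nj}\xi_i\otimes w_{ns}$ by $\theta(v_{nj})w_{ns}\in\cM$, and let $c_i'$ be the coefficient of the resulting vector.
This vector lies in the subcorrespondence $z\cM$, so $\dim c_i'\leq d$.
Both $(b'_i)$ and $(c'_i)$ are bounded by \eqref{eq:X}.
Fix $(g,a)\in\Gamma\times D$.
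Then $b_i'(g,a)-c_i'(g,a)$ is a sum of a fixed number of terms
\[x\,\beta_h\bigl(b^0_i(g',a')-c^0(g',a')\bigr)\,x',\]
where $h,g',a'$ do not depend on $i$, and $x,x'\in\fB$ are bounded independently of $i$.
Hence it tends to $0$ in $\|\cdot\|_2$.
\end{proof}

\begin{Lem}\label{Lem:step}
Let $(b_j)$ be a $d_0$-thin sequence.
Let $\fF\subset\Gamma\times D$ be finite, and let $\epsilon,d>0$.
Then for every sufficiently large $j$, there is a $(d_0+d)$-thin sequence $(b'_i)$ with $\|b'_i(g,a)-b_j(g,a)\|\leq\epsilon$ for all $i$ and all $(g,a)\in\fF$.
\end{Lem}
\begin{proof}
Let $(c_j)$ witness the thinness, and let $C$ bound all $\|b_j\|$ and $\|c_j\|$.
Let $\delta$ be given by Lemma \ref{Lem:small} for $\fF$, $\epsilon/3$, $d$, and $C$.

We claim that there is $\delta'>0$ with the following property.
Let $b,b''$ be $\fB$-valued coefficients of norm at most $C$, with $\|b(g,a)-b''(g,a)\|_2<\delta'$ on $\fF$.
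Then there are positive contractions $f,f'\in\fB$ such that $\rk f\leq\delta$ and
\begin{equation}\label{eq:cut}
\|b(g,a)-(b'')^{f'}(g,a)-b^f(g,a)\|\leq\epsilon/3\qquad\text{on }\fF.
\end{equation}
Suppose not.
Counterexamples for $\delta'=1/n$, $n\in\IN$, define elements $b(g,a)$ and $b''(g,a)$ of $\ell^\infty(\IN,\fB)$ for $(g,a)\in\fF$.
Their differences lie in the invariant ideal $\mathfrak J$ of $\|\cdot\|_2$-null sequences.
Take a quasicentral, asymptotically $\Gamma$-invariant approximate unit $(e_\lambda)$ of $\mathfrak J$; it exists by the usual convexity argument (cf.~\cite{Kas}, Lemma 1.4).
Put $f_\lambda:=(2e_\lambda-1)_+$ and $f'_\lambda:=(1-f_\lambda^2)^{1/2}$.
Both nets are asymptotically central and invariant, and $f_\lambda'y\rightarrow0$ for $y\in\mathfrak J$.
So \eqref{eq:cut} holds in $\ell^\infty(\IN,\fB)$ for large $\lambda$.
The $n$-th component of $f_\lambda$ has $\rk$ at most $4\|e_{\lambda,n}\|_2^2$, which tends to $0$ as $n\rightarrow\infty$.
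This contradiction proves the claim.

Now let $j$ be so large that $\|b_j(g,a)-c_j(g,a)\|_2<\delta'$ on $\fF$.
By Lemma \ref{Lem:form}, choose $\fB$-valued coefficients $b_i''$ of norm at most $C$ which converge to $c_j$ pointwise in $\|\cdot\|_2$.
We may assume that the claim applies to $b_j$ and $b_i''$ for every $i$, and yields $f_i,f_i'$.
The sequence $((b_i'')^{f_i'})_i$ is $d_0$-thin.
Since $\rk b_j^{f_i}(e,1)\leq\delta$, Lemma \ref{Lem:small} gives a $d$-thin sequence which is within $\epsilon/3$ of $(b_j^{f_i})_i$ on $\fF$.
The sum of these two sequences is as required.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop:bimodule}]
Let $D_0\subset D$ be a countable dense $\Gamma$-invariant $\ast$-subalgebra over $\mathbb Q[i]$ containing $1$ and $a_0$.
Write $\Gamma\times D_0$ as an increasing union of finite sets $\fF_n$ containing $(e,1)$ and $(e,a_0)$.
Choose $\epsilon_n>0$ with $\sum_n\epsilon_n<\tau(a_0)/2$.

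By Lemma \ref{Lem:form}, $c^0$ is the limit of a $1$-thin sequence.
Starting from it, apply Lemma \ref{Lem:step} repeatedly, with the data $\fF_n$, $\epsilon_n$, $2^{-n}$ at the $n$-th step.
Each time select a sufficiently late term $b^{(n)}$ of the current sequence.
We obtain $\fB$-valued coefficients $b^{(n)}$ and $\cM$-valued coefficients $c^{(n)}$ such that
\begin{itemize}
\item $\tr(b^{(1)}(e,a_0)(p))>\tau(a_0)/2$ for all $p\in P$,
\item $\|b^{(n+1)}(g,a)-b^{(n)}(g,a)\|\leq\epsilon_n$ on $\fF_n$,
\item $\dim c^{(n)}\leq2$, and $\|b^{(n)}(g,a)-c^{(n)}(g,a)\|_2\leq1/n$ on $\fF_n$.
\end{itemize}
The norms $\|b^{(n)}\|$ are bounded.
Hence $b^{(n)}$ converges pointwise in norm to a $\fB$-valued coefficient $b$.
Let $\xi$ be a vector with coefficient $b$, and let $\cH$ be the closed submodule generated by the vectors $a(g\xi)$, $(g,a)\in\Gamma\times D_0$.
It is a $\Gamma$-correspondence.

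The Gram matrix of finitely many of these generators is the $\|\cdot\|_2$-limit of the corresponding matrices \eqref{eq:Gram} for $c^{(n)}$.
In a finite von Neumann algebra, the trace of the support projection is $\|\cdot\|_2$-lower semicontinuous.
So each such Gram matrix has $\rk$ at most $2$, which proves (1).
The element $\ip{\xi,a_0\xi}=b(e,a_0)$ has positive trace at every $p\in P$.
Since $S$ is simple, it is full in $C(P,S)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thmint:Main}]
Put $A:=D\otimes C(P)\otimes S$.
It has a tracial state, and its action is amenable by Lemma \ref{Lem:P} (1).
It has the form required in Lemma \ref{Lem:Toeplitz}, because $S\cong S\otimes\cZ$.
We define two countable families of $\Gamma$-correspondences over $A$.
In both we identify $S\otimes S$ with $S$.

Let $U$ run over a countable base of non-empty open sets of $P$.
The map $\pi_U$ induces an equivariant unital $\ast$-homomorphism
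\[\rho_U\colon C(P)\rightarrow C(P)\otimes C(\Omega)\subset C(P)\otimes S.\]
Let $E_U$ be $A$ with the left action $\mathrm{id}_D\otimes\rho_U\otimes\mathrm{id}_S$.
It has dimension $1$ for every tracial state.

Let $a$ run over a countable set of nonzero positive elements which meets every nonzero ideal of $D$.
Take $\cH_a$ and $\xi_a$ from Proposition \ref{Prop:bimodule}.
Put $E_a:=D\otimes\cH_a\otimes S$, which is a Hilbert module over $D\otimes\fB\otimes S=A$.
For the left action, let $D$ act on $\cH_a$, let $C(P)$ act on $\cH_a$ by central multiplication, and let $S$ act on the last tensor factor.
These three actions commute, so they define an equivariant left action of $A$.
The dimension of $E_a$ is at most $2$ for every tracial state.

Let $I\subset A$ be a nonzero ideal with $\ip{E,IE}\subset I$ for all these correspondences $E$.
By Kirchberg's slice lemma and the simplicity of $S$, the ideal $I$ contains an element $a\otimes f\otimes1$.
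Here $a$ is in our countable set, and $f\geq0$ is strictly positive on some $U$ in our base.
By Lemma \ref{Lem:P} (2), $\rho_U(f)$ is nonzero at every point of $P$, hence full.
Using $E_U$, we get $a\otimes1\otimes1\in I$.
Using $E_a$, we get $1\otimes\ip{\xi_a,a\xi_a}\otimes1\in I$.
This element is full, so $I=A$.

Let $\cT$ be given by Lemma \ref{Lem:Toeplitz}, and put $B:=\cT\otimes S$.
Then $B$ is unital, simple, separable, nuclear, and $\cZ$-stable.
It has a tracial state, hence it is stably finite.
The action on $B$ is amenable because the action on $\cT$ is.
It is strongly outer, because every tracial von Neumann completion of $B$ has the tensor factor $\cR$, on which $\Gamma$ acts outerly.

Finally, let $H\subset\Gamma$ be a finite subgroup.
It fixes a point of the convex set $P$, so $\IC\subset C(P)$ is an $H$-equivariant homotopy equivalence.
As an $H$-\Cs-algebra, $S\cong\cZ^{\otimes H}\otimes\cZ$.
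The $H$-th tensor power of a KK-equivalence is a KK$^H$-equivalence (\cite{CEKN}, Section 2, following Izumi and Szab\'o).
Hence $\IC\subset S$ is a KK$^H$-equivalence.
Therefore each of the inclusions $D\subset A\subset\cT\subset B$ is a weak equivalence.
\end{proof}

\begin{Rem}
We add two comments on the algebra $B$.

\vspace{5pt}
\noindent
(1): The embedding $D\rightarrow B$ is an ordinary KK-equivalence.
Hence $B$ satisfies the universal coefficient theorem exactly when $D$ does.
In that case, if $\Gamma$ has the Haagerup property, the action falls under the classification theorem of \cite{Gar}.

\vspace{5pt}
\noindent
(2): For $D=\IC$, the group K$_0(B)\cong\IZ$ is generated by $[1_B]$.
Thus every projection of $B$ has integer trace.
Since the traces of $B$ are faithful, $B$ has no projections other than $0$ and $1$.
\end{Rem}

\begin{proof}[Proof of Theorem \ref{Thmint:Range}]
Denote the action on $J$ by $\alpha$.
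By Bott periodicity, $J$ is KK$^\Gamma$-equivalent to $J_1:=C_0((0,1)^2)\otimes J$.
This is a subalgebra of the cone $J_2:=C_0((0,1]\times(0,1))\otimes J$.
For $s\in[0,1]$, let $\lambda_s$ be the endomorphism of $J_2$ given by $(\lambda_sx)(t,t'):=x(st,t')$.

Choose finitely supported functions $\chi_n\colon\Gamma\rightarrow[0,1]$ with $\chi_n(e)=1$ and
\[|\chi_n(g^{-1}h)-\chi_n(h)|\leq1/n\qquad(g\in\Sigma_n,\ h\in\Gamma).\]
Put $V_n:=\Sigma_n\supp\chi_n$, and let $r_{n,h}$ be the $V_n^{-1}V_n$-markers.
Let $(x_i)$ be a dense sequence in $J_2$.
Cones are quasidiagonal \cite{Voi}.
So there are completely positive contractions $\psi_n\colon J_2\rightarrow\IM_{k_n}$ which are multiplicative and isometric up to $1/n$ on the compact set
\[\{\lambda_s\alpha_h^{-1}(x_i):s\in[0,1],\ h\in V_n,\ i\leq n\}.\]
Put $C_n:=C_0((0,1]\times\Omega)\otimes\IM_{k_n}$, with $\Gamma$ acting on $\Omega$.
Define $\Phi_n\colon J_2\rightarrow C_n$ by
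\[\Phi_n(x)(s,\omega):=\sum_{h\in\Gamma}\psi_n\bigl(\lambda_{s\chi_n(h)r_{n,h}(\omega)}\,\alpha_h^{-1}(x)\bigr).\]
For each $\omega$, at most one $h\in V_n$ has $r_{n,h}(\omega)\neq0$.
Hence the $\Phi_n$ are completely positive contractions, and they are asymptotically multiplicative.
Evaluation at $(1,\delta_e)$ shows that they are asymptotically isometric.
The translate of $\Phi_n(x)$ by $g$ is given by the formula for $\Phi_n(\alpha_g(x))$, with $\chi_n(g^{-1}h)$ in place of $\chi_n(h)$.
So for $g\in\Sigma_n$, the two differ by at most $\sup_{|s-s'|\leq1/n}\|\lambda_sx-\lambda_{s'}x\|$, which tends to $0$.

We thus obtain an equivariant embedding $J_1\rightarrow\prod_nC_n/\bigoplus_nC_n$.
Let $D_1\subset\prod_nC_n$ be the preimage of its range.
It is separable and nuclear, being an extension of $J_1$ by $\bigoplus_nC_n$.
This ideal is equivariantly contractible.
For each finite subgroup, averaging $(\Phi_n)_n$ gives an equivariant completely positive contractive section.
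Hence $D_1\rightarrow J_1$ is a weak equivalence.

The unitization $D$ of $D_1$ embeds unitally into $\prod_nC([0,1]\times\Omega)\otimes\IM_{k_n}$.
A weighted sum of the Lebesgue traces on the factors is therefore a faithful invariant tracial state on $D$.
Moreover $D$ is weakly equivalent to $\IC\oplus J$, with $[1_D]$ corresponding to $(1,0)$.
Now apply Theorem \ref{Thmint:Main} to $D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thmint:State}]
Let $\Gamma$ be any countable group.
Put $A:=c_0(\Gamma)\otimes\cZ$, with the left translation action.
This action is amenable, and $A$ has a tracial state.
As in \cite{Suzsf}, we use right translations to connect the ideals.
For $s\in\Gamma$, let $E_s$ be $A$ with the left action twisted by the right translation by $s$.
These are $\Gamma$-correspondences with $\dim_\tau E_s=\|\tau\|$.
They satisfy condition (2) of Lemma \ref{Lem:Toeplitz}, since every ideal of $A$ has the form $c_0(X)\otimes\cZ$ with $X\subset\Gamma$.
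So we obtain an amenable action on a simple separable nuclear \Cs-algebra $\cT$ with a tracial state.
Tensor it with the trivial action on the Razak--Jacelon algebra $\mathcal W$ \cite{Jac}.
The algebra $\cT\otimes\mathcal W$ is simple and $\cZ$-stable, and it has a tracial state.
It is stably projectionless, because its K$_0$-group vanishes and its trace is faithful.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AAP} C.~A.~Akemann, J.~Anderson, G.~K.~Pedersen, \emph{Excising states of \Cs-algebras}. Canad. J. Math. 38 (1986).
\bibitem{AD} C.~Anantharaman-Delaroche, \emph{Syst\`emes dynamiques non commutatifs et moyennabilit\'e}. Math. Ann. 279 (1987).
\bibitem{AS} O.~Angel, Y.~Spinka, \emph{Pairwise optimal coupling of multiple random variables}. Preprint (2019).
\bibitem{BO} N.~P.~Brown, N.~Ozawa, \emph{\Cs-algebras and finite-dimensional approximations}. Grad. Stud. Math. 88, Amer. Math. Soc. (2008).
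\bibitem{BEW} A.~Buss, S.~Echterhoff, R.~Willett, \emph{Amenability and weak containment for actions of locally compact groups on \Cs-algebras}. arXiv:2003.03469.
\bibitem{CEKN} S.~Chakraborty, S.~Echterhoff, J.~Kranz, S.~Nishikawa, \emph{K-theory of noncommutative Bernoulli shifts}. Math. Ann. 388 (2024).
\bibitem{Con} A.~Connes, \emph{Classification of injective factors}. Ann. of Math. 104 (1976).
\bibitem{FSZ} J.~Frisch, B.~Seward, A.~Zucker, \emph{Minimal subdynamics and minimal flows without characteristic measures}. Forum Math. Sigma 12 (2024).
\bibitem{GS} J.~Gabe, G.~Szab\'o, \emph{The dynamical Kirchberg--Phillips theorem}. Acta Math. 232 (2024).
\bibitem{Gar} E.~Gardella, \emph{A classification theorem for amenable, strongly outer actions}. arXiv:2612.11494.
\bibitem{GGKNV} E.~Gardella, S.~Geffen, J.~Kranz, P.~Naryshkin, A.~Vaccaro, \emph{Tracially amenable actions and purely infinite crossed products}. arXiv:2211.16872.
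\bibitem{Haa} U.~Haagerup, \emph{Quasitraces on exact \Cs-algebras are traces}. C. R. Math. Acad. Sci. Soc. R. Can. 36 (2014).
\bibitem{HK} N.~Higson, G.~Kasparov, \emph{E-theory and KK-theory for groups which act properly and isometrically on Hilbert space}. Invent. Math. 144 (2001).
\bibitem{Jac} B.~Jacelon, \emph{A simple, monotracial, stably projectionless \Cs-algebra}. J. Lond. Math. Soc. 87 (2013).
\bibitem{Kas} G.~Kasparov, \emph{Equivariant KK-theory and the Novikov conjecture}. Invent. Math. 91 (1988).
\bibitem{Kum} A.~Kumjian, \emph{On certain Cuntz--Pimsner algebras}. Pacific J. Math. 217 (2004).
\bibitem{LN} M.~Laca, S.~Neshveyev, \emph{KMS states of quasi-free dynamics on Pimsner algebras}. J. Funct. Anal. 211 (2004).
\bibitem{MS} H.~Matui, Y.~Sato, \emph{Strict comparison and $\cZ$-absorption of nuclear \Cs-algebras}. Acta Math. 209 (2012).
\bibitem{Mey} R.~Meyer, \emph{On the classification of group actions on \Cs-algebras up to equivariant KK-equivalence}. Ann. K-Theory 6 (2021).
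\bibitem{MN} R.~Meyer, R.~Nest, \emph{The Baum--Connes conjecture via localisation of categories}. Topology 45 (2006).
\bibitem{OS} N.~Ozawa, Y.~Suzuki, \emph{On characterizations of amenable \Cs-dynamical systems and new examples}. Selecta Math. 27 (2021).
\bibitem{Pim} M.~V.~Pimsner, \emph{A class of \Cs-algebras generalizing both Cuntz--Krieger algebras and crossed products by $\IZ$}. Fields Inst. Commun. 12 (1997).
\bibitem{Ror} M.~R{\o}rdam, \emph{The stable and the real rank of $\cZ$-absorbing \Cs-algebras}. Internat. J. Math. 15 (2004).
\bibitem{Sch} C.~Schafhauser, \emph{Subalgebras of simple AF-algebras}. Ann. of Math. 192 (2020).
\bibitem{Suzeq} Y.~Suzuki, \emph{Simple equivariant \Cs-algebras whose full and reduced crossed products coincide}. J. Noncommut. Geom. 13 (2019).
\bibitem{Suz21} Y.~Suzuki, \emph{Equivariant $\mathcal O_2$-absorption theorem for exact groups}. Compos. Math. 157 (2021).
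\bibitem{Suzsf} Y.~Suzuki, \emph{Every countable group admits amenable actions on stably finite simple \Cs-algebras}. arXiv preprint (2022).
\bibitem{SuzP} Y.~Suzuki, \emph{Amenable actions on finite simple \Cs-algebras arising from flows on Pimsner algebras}. arXiv:2305.13056.
\bibitem{SuzAF} Y.~Suzuki, \emph{Free groups amenably act on unital simple AF-algebras}. arXiv:2610.01460.
\bibitem{Sza} G.~Szab\'o, \emph{Equivariant property (SI) revisited}. Anal. PDE 14 (2021).
\bibitem{Voi} D.~Voiculescu, \emph{A note on quasi-diagonal \Cs-algebras and homotopy}. Duke Math. J. 62 (1991).
\end{thebibliography}
\end{document}
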